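\documentclass[english,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\pl}{\operatorname{pl}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tr}{\mathsf{T}}

\begin{document}

\title{Verification Decoding of Subbands:\\
A Worst-Case Sparse Fourier Transform from $O(k)$ Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the discrete Fourier transform (DFT) of a signal whose
length $n$ is a power of two and whose spectrum has at most $k$ non-zero
entries. For arbitrary supports and polynomially bounded integer
coefficients, the fastest known algorithm uses $O(k\log n)$ samples and
$O(k\log n)$ time. Algorithms that use $O(k)$ samples at comparable speed
have required a random support. We remove that requirement. Every such
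spectrum is recovered, with probability at least $9/10$, from $O(k)$
non-adaptive samples in time $O(k\log k+k(\log\log n)^{O(1)})$ on a word RAM
with $O(\log n)$-bit words. The number of samples is optimal, and the term
$k\log k$ comes entirely from dense DFTs of total length $O(k)$. Arbitrary
complex coefficients are recovered to inverse-polynomial accuracy with the
same numbers of samples and operations, using longer words.

The algorithm is a verification decoder whose check nodes are frequency
subbands holding up to about $\log n$ tones each. A regularized and
randomized form of Prony's method decodes a well-separated tone even if the
rest of its subband is badly conditioned. Values on which three independent
checks agree are verified and peeled off.
\end{abstract}

\section{Introduction}

The sparse Fourier transform is a compressed sensing (CS) problem in which
the measurement matrix is not ours to design. One may read a few entries of
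a length-$n$ signal, and one must find its spectrum, which is known to have
at most $k$ non-zero entries. Both the number of entries read and the
running time matter. A dense transform with $k$ unknowns takes $k$ samples
and $O(k\log k)$ operations, and it is natural to ask whether the sparse
problem costs any more.

In this paper, we approach the question through verification decoding. This
method was introduced by Luby and Mitzenmacher \cite{LM} and appeared in CS
as Sudocodes \cite{SBB}. Zhang and Pfister \cite{ZP} showed that it recovers
strictly sparse signals with an oversampling ratio that stays bounded as the
signal becomes sparser. The usual logarithmic factor disappears because a
noiseless real measurement carries many bits. A value reported by separate
checks can then be trusted and subtracted. We use this idea to remove the
logarithmic factor from the sparse Fourier transform.

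For worst-case supports, the fastest known algorithm is due to Hassanieh,
Indyk, Katabi and Price \cite{HIKP}; see \cite{CL} for a recent account of
the area. It assumes that $n$ is a power of two and that the coefficients
are integers of size $n^{O(1)}$. It uses $O(k\log n)$ samples and time and
succeeds with constant probability. Reducing the number of samples was left
open there. Prony's method needs only $2k$ samples, and the implementation
in \cite{GHIKPS} takes $O(k^2+k(\log\log n)^{O(1)})$ operations. Fast
polynomial arithmetic can replace $k^2$ by $k$ times several logarithms, but
the method is exponentially ill-conditioned when frequencies cluster.

More is known for random supports. Pawar and Ramchandran \cite{PR} obtain
$O(k)$ samples and $O(k\log k)$ operations by peeling, for lengths with
suitable coprime factors. Ghazi et al.\ \cite{GHIKPS} obtain $O(k)$ samples
and $O(k\log k+k(\log\log n)^{O(1)})$ operations on two-dimensional grids.
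Both form their checks by aliasing, which cannot separate frequencies that
lie in one residue class. The filters in \cite{GMS,HIKP} work for every
support. However, a filter that creates $k$ bins with negligible leakage has
length about $k\log n$. To our knowledge, it has been open whether $O(k)$
samples are compatible even with $O(k\log n)$ time in the worst case.

\subsection{Main Contribution}

We obtain the average-case bounds of \cite{GHIKPS} for every one-dimensional
support. There are three steps.
\begin{enumerate}
\item We filter into only about $k/\log n$ subbands, so that the filter has
length $O(k)$. A typical subband then holds $O(\log n)$ tones. We show that
$O(\log n)$ bits of precision suffice to separate a typical tone from all
others in its subband.
\item We give a subband decoder that needs only this \emph{per-tone}
condition and runs in nearly linear time at finite precision. This is the
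main technical step. Our randomization controls only pairs of frequencies,
so it gives no guarantee that a whole subband is well conditioned.
\item The subband decoder also produces false tones. We show that
verification by three independent checks makes the number of unresolved
coefficients fall doubly exponentially, with false verifications included in
the count.
\end{enumerate}

Several ingredients come from earlier work. Random dilation followed by
filtering is used in \cite{GMS,HIKP}, and \cite{HIKP} combines it with
peeling. Prony's method is applied inside aliasing bins in \cite{GHIKPS},
with logarithmic load, and in \cite{JX}. Matrix pencils are applied inside
filtered bins in \cite{CD}. Random roots of unity are used to condition
Prony's method in \cite{GLL}, and over-parameterized annihilating filters
are classical in spectral estimation \cite{KT}.

\subsection{Structure of the Paper}

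Section \ref{sec:bg} fixes the model and collects numerical tools, and
Section \ref{sec:main} lists the results. Section \ref{sec:scan} constructs
and decodes the checks. Section \ref{sec:peel} analyzes verification and
peeling. Lower bounds are discussed in Section \ref{sec:it}, and Section
\ref{sec:concl} concludes. The finite-precision arguments are in the
appendices.

\section{Background on Verification and Sparse Transforms}\label{sec:bg}

\subsection{Signal Model}

Write $e(\theta)=\exp(2\pi\mathrm{i}\theta)$, and let $\|\theta\|$ be the
distance from $\theta$ to the nearest integer. Logarithms are to base two.
Let $n\ge2$ be a power of two, let $1\le k\le n$, and let $L\ge1$. The signal
is
\[
x_t=\sum_{f\in\mathbb{Z}_n}a_f\,e(ft/n),\qquad t\in\mathbb{Z}_n,
\]
where $a$ has at most $k$ non-zero entries and $|a_f|\le L$. The decoder
knows $n$, $k$ and $L$. In the \emph{integer case}, every $a_f$ lies in
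$\mathbb{Z}[\mathrm{i}]$; this includes the model of \cite{HIKP}. In the
\emph{complex case}, there is no such restriction. The input is a fixed
array $\tilde x$ that approximates $x$ to an accuracy given in Theorem
\ref{thm:main}. All probabilities refer to the decoder's own random choices.

Let $b_*$ be the least power of two with $b_*\ge64+\log(nL)$. Throughout,
$b\ge b_*$ is a power of two that sets the working precision. We use a word
RAM with multiplication, division and random words. A word has at least $b$
bits, so arithmetic on $O(b)$-bit fixed-point numbers takes constant time.
The symbol $\pl(b)$ stands for a factor $(\log b)^{O(1)}$. Sparse vectors
are stored as lists. A list of length $p\le2^b$ can be sorted in time
$O(p\log\log p)\le p\pl(b)$ \cite{Han}.

\subsection{Verification Decoding}

In \cite{LM,SBB,ZP}, each check node is one weighted sum of signal entries.
A variable is verified when its checks determine its value, for instance
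when two of them show the same number. Its contribution is then removed from
all measurements. The analysis in \cite{ZP} uses density evolution on a
random graph, and continuous edge weights make false verification an event
of probability zero.

In our setting, a check node is a subband and its measurement is a short
vector. The graph is not locally a tree, and false verification can occur.
We therefore replace density evolution by a first-moment recursion. A
falsely verified value becomes one more non-zero entry of the residual, to
be corrected in a later round.

\subsection{Analysis Tools}

Polynomials are identified with their coefficient vectors. To \emph{compute}
a quantity means to approximate it within $2^{-Cb}$ for any prescribed
constant $C$, given inputs of modulus $2^{O(b)}$. We use three known facts.

First, the exponential, sine and arctangent can be evaluated on bounded
intervals to $\beta$ bits with $(\log\beta)^{O(1)}$ arithmetic operations on
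$O(\beta)$-bit numbers \cite{Brent}. For $\beta\le b\pl(b)$, this takes time
$\pl(b)$.

Second, a dense DFT whose length $M\le2^b$ is a power of two can be computed
in time $O(M\log M)+M\pl(b)$ by the fixed-point FFT. Rounding errors grow by
a factor of at most $2^{O(b)}$, and the second term pays for the roots of
unity.

Third, we use Pan's factorization theorem \cite{Pan}, in the form stated in
\cite[Thm.~2]{MSW}. Let $p$ be monic of degree $q$ with all roots in the unit
disc, and let $\beta\ge q\log q$. Then one can find $\xi_1,\dots,\xi_q$ with
\begin{equation}\label{eq:pan}
\Bigl\|p-\prod_i(X-\xi_i)\Bigr\|_1\le2^{-\beta}\|p\|_1
\end{equation}
using $q(\log\beta)^{O(1)}$ operations at a precision of $O(\beta)$ bits.

The next lemma records standard fast algorithms with the precision that we
need. Part (iii) is a non-uniform FFT based on Taylor expansion, as in
\cite{AD}.

\begin{lem}\label{lem:tools}
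Let $q=O(b)$ and $p\le2^b$, and let $M\le2^b$ be a power of two. Assume that
each point below is available to $b\pl(b)$ bits in time $\pl(b)$.
\begin{enumerate}
\item[(i)] Polynomials of degree less than $q$ can be multiplied, and
evaluated at $q$ points of the closed unit disc, in time $q\pl(b)$.
\item[(ii)] For $|z_\nu|\le1$, the sums $\sum_{\nu=1}^pc_\nu z_\nu^j$,
$0\le j<q$, can be computed in time $(p+q)\pl(b)$.
\item[(iii)] For $\theta_\nu\in\frac1n\mathbb{Z}\cap[0,1)$, the sums
$\sum_{\nu=1}^pc_\nu e(\theta_\nu t)$, $0\le t<M$, can be computed with dense
DFTs of total length $O(M)$ and $(p+M)\pl(b)$ further operations.
\end{enumerate}
\end{lem}
\begin{IEEEproof}
The proof is in Appendix \ref{app:tools}.
\end{IEEEproof}

\section{Main Results}\label{sec:main}

We state the results here for $L=n^{O(1)}$. Statements (i)--(iii) are proved
for general $L$ in Theorem \ref{thm:main}, and (iv) is proved in Section
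\ref{sec:it}. None of them makes an assumption on the support.

(i) [Integer spectra] There is an algorithm that reads $O(k)$ samples, at
positions chosen independently of the signal, and returns $a$ exactly with
probability at least $9/10$. It uses $O(\log n)$-bit words and always stops
within time
\[
O\bigl(k\log k+k(\log\log n)^{O(1)}\bigr).
\]
This is $O(k\log n)$ for every $k$ and $o(k\log n)$ for $k=n^{o(1)}$. It is
$O(k\log k)$ once $\log k\ge(\log\log n)^C$, for an absolute constant $C$.

(ii) [Complex spectra] With words of $(\log n)^{O(1)}$ bits, the same numbers
of samples and operations give $\hat a$ with $\|a-\hat a\|_1\le1/(4L)$, with
probability at least $9/10$. If all non-zero coefficients have modulus at
least $1/L$, this determines the support exactly.

(iii) [Reduction to dense transforms] Both algorithms consist of dense DFTs
of total length $O(k)$ and $k(\log\log n)^{O(1)}$ other operations.

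(iv) [Converse] In the setting of (i) with $L=n$, every algorithm needs
$\Omega(k)$ samples.

\section{Subband Decoding}\label{sec:scan}

One layer of checks, together with its decoder, will be called a
\emph{scan}. Its behavior is described by the following theorem.

\begin{thm}\label{thm:scan}
Let $m$ be a power of two with $4\le m\le2^{25}n$. Let $d\in\mathbb{C}^n$
have $s$ non-zero entries and satisfy $\|d\|_1\le2^b$. Choose $\sigma$
uniformly among the odd residues modulo $n$, and put $\theta_f=\sigma f/n$.
Suppose that we are given numbers $u_t$, determined by $\sigma$, with
\begin{equation}\label{eq:input}
\Bigl|u_t-\sum_fd_f\,e(\theta_ft)\Bigr|\le2^{-60b},\qquad0\le t<256m.
\end{equation}
There is a randomized procedure that returns a vector $\hat d$ with at most
$32m$ non-zero entries such that, for every fixed $f\in\mathbb{Z}_n$,
\begin{equation}\label{eq:scan}
\Pr\bigl[\,|\hat d_f-d_f|>2^{-b}\,\bigr]\le\frac{20s}{m}+2^{-b}.
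\end{equation}
It always uses one dense DFT of length $256m$ and at most $m\pl(b)$ further
operations.
\end{thm}

Note that \eqref{eq:scan} also covers frequencies outside the support.
Verification will depend on this. The proof needs four lemmas, in which
\[
r=\min(m,b),\qquad B=m/r,\qquad K=16B,\qquad M=256m,\qquad\epsilon=2^{-20b}.
\]
Since $r\le b$ and $b\ge64$, factors such as $512r^2$ are smaller than $2^b$.
We use this, and $M\le2^b$, without comment.

\subsection{Construction of the Checks}

For $0\le h<K$, \emph{cell} $h$ is the arc
$[\frac hK-\frac1{2K},\frac hK+\frac1{2K})$ of $\mathbb{R}/\mathbb{Z}$, and
\emph{band} $h$ is the larger set
$\{\theta:\|\theta-\frac hK\|\le\frac1{2B}\}$. Check $h$ sees the tones in
its band and reports only those in its cell. The filter is
\[
\Phi(\theta)=\Bigl(\frac1B\sum_{t=0}^{B-1}e(t\theta)\Bigr)^{128b}
=\sum_{t=0}^{128b(B-1)}\phi_t\,e(t\theta).
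\]

\begin{lem}\label{lem:bank}
We have $|\Phi(\theta-h/K)|\ge2^{-b}$ for $\theta$ in cell $h$. Put
$z_f=e(B\theta_f)$. With one DFT of length $M$ and $m\pl(b)$ further
operations, one can find $O(b)$-bit numbers $y_{h,j}$, for $0\le h<K$ and
$0\le j\le2r-2$, such that $|y_{h,j}|\le2^{b+1}$ and
\begin{equation}\label{eq:band}
\Bigl|y_{h,j}-\sum_{f:\ \theta_f\text{ in band }h}
d_f\,\Phi(\theta_f-h/K)\,z_f^j\Bigr|\le\epsilon^2.
\end{equation}
\end{lem}
\begin{IEEEproof}
Clearly $|\Phi|\le1$. If $\|\theta\|\le1/(32B)$, centering the inner sum and
taking its real part gives $|\Phi(\theta)|\ge\cos(\pi/32)^{128b}\ge2^{-b}$.
If $B\ge2$ and $\|\theta\|\ge1/(2B)$, summing the geometric series gives
\begin{equation}\label{eq:stop}
|\Phi(\theta)|\le\bigl(B\sin\tfrac{\pi}{2B}\bigr)^{-128b}\le2^{-64b}.
\end{equation}

Let $u_t^*=\sum_fd_fe(\theta_ft)$. For $0\le t<M$, write
$u_t^*=\sum_{l\in\mathbb{Z}_M}U_l\,e(lt/M)$, so that $|U_l|\le2^b$. Either
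$B=1$ or $Bb=m$, and hence $128b(B-1)+B(2r-2)<M$. We may therefore
substitute both expressions for $u^*$ into
$\sum_t\phi_te(-ht/K)u^*_{t+Bj}$. This yields
\begin{equation}\label{eq:two}
\sum_fd_f\,\Phi(\theta_f-h/K)\,z_f^j
=e(hj/16)\sum_{l\in\mathbb{Z}_M}U_{l+hM/K}\,\Phi(l/M)\,
e\Bigl(\frac{lj}{256r}\Bigr).
\end{equation}
Define $y_{h,j}$ by the right side, keeping only $-128r\le l<128r$ and
computing $U$ from $u$ in place of $u^*$.

By \eqref{eq:stop}, the omitted terms on the right total at most
$M2^{-63b}$. The terms on the left from outside the band total at most
$2^{-63b}$. When $B=1$, there are no terms of either kind. The errors in
\eqref{eq:input} contribute at most $256r2^{-60b}$. With rounding errors
below $2^{-50b}$, this proves \eqref{eq:band} and hence the bound on
$|y_{h,j}|$.

The $256r$ values $\Phi(l/M)$ are obtained from the closed form by repeated
squaring. Each $h$ then needs a DFT of length $256r$, at cost $r\pl(b)$, and
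$Kr=16m$.
\end{IEEEproof}

We measure how crowded a frequency $f\in\mathbb{Z}_n$ is by its \emph{load}
\[
\lambda(f)=\sum_{\substack{g\ne f,\ d_g\ne0\\ \|\theta_f-\theta_g\|\le1/B}}
\log\frac{2}{B\|\theta_f-\theta_g\|}.
\]

\begin{lem}\label{lem:load}
For every fixed $f$, we have $\Pr[\lambda(f)>r/2]\le20s/m$. Suppose that
$\lambda(f)\le r/2$ and that $\theta_f$ is in cell $h$. Then at most $r-2$
support frequencies $g\ne f$ have $\theta_g$ in band $h$, and they satisfy
$\prod_g2/|z_f-z_g|\le2^b$.
\end{lem}
\begin{IEEEproof}
Let $q\ge2$ be the order of $f-g$ in $\mathbb{Z}_n$. Modulo one,
$\theta_f-\theta_g$ is uniform on the $\varphi(q)=q/2$ reduced fractions with
denominator $q$. At most $2\eta q$ of these lie within $\eta$ of zero. Thus,
as in \cite{HIKP},
\begin{equation}\label{eq:pair}
\Pr[\,\|\theta_f-\theta_g\|\le\eta\,]\le2\eta q/\varphi(q)=4\eta.
\end{equation}
Integrating the tail, the expected contribution of $g$ to $\lambda(f)$ is at
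most $\frac4B(1+\int_1^\infty2^{1-t}dt)<10/B$. Markov's inequality gives the
first claim.

For $\theta_g$ in band $h$, the number $w=B\|\theta_f-\theta_g\|$ is at most
$17/32$. So $g$ contributes $\log(2/w)\ge1$ to the load, and
$|z_f-z_g|=2\sin(\pi w)\ge w$. There are therefore at most $r/2\le r-2$ such
$g$, and the product is at most $2^{r/2}$.
\end{IEEEproof}

\subsection{Decoding a Single Check}

Fix a check and drop the index $h$. Let $H=(y_{i+j})_{0\le i,j<r}$. Prony's
method would look for a null vector of $H$. We instead apply a soft
projection to a random vector. Let $v\in\mathbb{R}^r$ have independent
entries, each uniform on $\{j/(r2^b):0\le j<2^b\}$. Put
\[
T=\epsilon^2(\epsilon^2I+H^*H)^{-1},
\]
and let $P$ be a polynomial of degree less than $r$ with
\begin{equation}\label{eq:P}
\|P-Tv\|_1\le\epsilon^2.
\end{equation}
Since $\|T\|\le1$ and $\|v\|_2\le r^{-1/2}$, we always have $\|P\|_1\le2$.

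\begin{lem}\label{lem:solve}
Whenever $|y_j|\le2^{b+1}$ for all $j$, a polynomial $P$ with $O(b)$-bit
coefficients that satisfies \eqref{eq:P} can be found in time $r\pl(b)$.
\end{lem}
\begin{IEEEproof}
The proof is in Appendix \ref{app:solve}.
\end{IEEEproof}

Let $\cL$ be the linear functional with $\cL(X^j)=y_j$ for $0\le j\le2r-2$.
The polynomial $P$ serves as an error locator. The matching evaluator, as in
Forney's formula \cite{Forney}, is
\[
\Omega(z)=\cL\Bigl(\frac{P(X)-P(z)}{X-z}\Bigr)
=\sum_{i\ge0}z^i\sum_{j\ge0}P_{i+j+1}\,y_j.
\]
Its coefficients come from one polynomial product. The next lemma assumes
nothing about the distances among $z_1,\dots,z_q$, and it allows $c=0$.

\begin{lem}\label{lem:local}
Let $z,z_1,\dots,z_q$ lie on the unit circle, with $q\le r-2$ and
$\prod_\nu2/|z-z_\nu|\le2^b$. Suppose that $|y_j|\le2^{b+1}$ and
$|y_j-cz^j-\sum_\nu c_\nu z_\nu^j|\le\epsilon^2$ for $0\le j\le2r-2$. Then:
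\begin{enumerate}
\item[(i)] $|P'(z)|\ge3\cdot2^{-3b}$ with probability at least $1-2^{-b}$
over $v$;
\item[(ii)] $|cP(z)|\le2^{b+1}\epsilon$;
\item[(iii)] $|\Omega(z)-cP'(z)|\le2^{-17b}+2^{3b}|P(z)|$.
\end{enumerate}
\end{lem}
\begin{IEEEproof}
Put $\Lambda(X)=\prod_\nu(X-z_\nu)/(z-z_\nu)$. Then $\Lambda(z)=1$,
$\Lambda(z_\nu)=0$ and $\|\Lambda\|_1\le2^b$. Hence every polynomial $R$ of
degree at most $r$ satisfies
\begin{equation}\label{eq:iso}
|\cL(R\Lambda)-cR(z)|\le2^b\epsilon^2\|R\|_1.
\end{equation}
The singular value decomposition of $H$ gives
\begin{equation}\label{eq:svd}
\|HT\|\le\epsilon/2,\qquad
\|(I-T)N\|_2\le\frac{\|HN\|_2}{2\epsilon}\quad\text{for all }N\in\mathbb{C}^r.
\end{equation}
The first bound and \eqref{eq:P} imply
$\|HP\|_\infty\le\epsilon/2+2^{b+1}\epsilon^2\le\epsilon$. Since
$(HP)_i=\cL(X^iP)$, it follows that
\begin{equation}\label{eq:ann}
|\cL(RP)|\le\epsilon\|R\|_1\qquad\text{whenever }\deg R<r.
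\end{equation}

For (i), take $N=(X-z)\Lambda$. It has degree less than $r$, and it satisfies
$N'(z)=1$ and $\|N\|_1\le2^{b+1}$. Applying \eqref{eq:iso} with
$R=X^i(X-z)$ gives $\|HN\|_\infty\le2^{b+1}\epsilon^2$. So
$\|(I-T)N\|_2\le\sqrt r\,2^b\epsilon$ by \eqref{eq:svd}. Let $\psi$ be the
row vector $(jz^{j-1})_{0\le j<r}$, which evaluates the derivative at $z$. As
$\|\psi\|_2\le r^{3/2}$, we get
\[
|\psi TN|\ge1-r^22^b\epsilon\ge\tfrac12.
\]
Some entry of $\psi T$ therefore has modulus at least $2^{-b-2}$. Fix all
entries of $v$ except the corresponding one. The $2^b$ possible values of
$\psi Tv$ are then at mutual distance at least
$2^{-2b-2}/r\ge8\cdot2^{-3b}$. At most one of them has modulus below
$4\cdot2^{-3b}$. Since $|P'(z)-\psi Tv|\le r\epsilon^2$, part (i) follows.

For (ii), combine \eqref{eq:iso} for $R=P$ with \eqref{eq:ann} for
$R=\Lambda$.

For (iii), let $Q=(P-P(z))/(X-z)$ and $\Lambda_1=(\Lambda-1)/(X-z)$. Then
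$\|Q\|_1\le2r$, $\|\Lambda_1\|_1\le r2^b$, and
\[
Q=Q\Lambda-P\Lambda_1+P(z)\Lambda_1.
\]
Apply $\cL$, and bound the three terms by \eqref{eq:iso}, \eqref{eq:ann} and
$|y_j|\le2^{b+1}$, respectively. This gives
\[
|\Omega(z)-cQ(z)|\le2r2^b\epsilon^2+r2^b\epsilon+r2^{2b+1}|P(z)|.
\]
Since $Q(z)=P'(z)$, part (iii) follows.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:scan}]
Compute the checks by Lemma \ref{lem:bank}, and start from $\hat d=0$. For
each $h$, carry out the following steps.
\begin{enumerate}
\item Draw $v$, and compute $P$ and $\Omega$.
\item Find $\zeta_1,\dots,\zeta_{2r}$ such that
$\tilde P=\epsilon\prod_i(X-\zeta_i)$ satisfies
$\|\tilde P-P\|_1\le2\epsilon$.
\item For each $\zeta_i$, compute $\zeta_i'=\zeta_ie(-h/16)$. If
$|\zeta_i'-1|\le1/2$, compute $h/K+\arg(\zeta_i')/(2\pi B)$ and round it to
the nearest multiple $\theta$ of $1/n$. If $\theta$ is in cell $h$, call
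$f=\sigma^{-1}(n\theta)\bmod n$ a \emph{candidate}.
\item For each distinct candidate $f$, compute $P(z_f)$, $P'(z_f)$,
$\Omega(z_f)$ and $\gamma_f=\Phi(\theta_f-h/K)$ within $\epsilon^2$. If the
computed values satisfy $|P(z_f)|\le2^{-16b}$ and $|P'(z_f)|\ge2^{-3b}$, set
\[
\hat d_f=\frac{\Omega(z_f)}{\gamma_fP'(z_f)}.
\]
\end{enumerate}

For Step 2, let $\rho=2^{\lceil(20b+2)/r\rceil}$. Since $\|P\|_1\le2$ and
$\epsilon\rho^r\ge4$, all roots of $P+\epsilon X^{2r}$ have modulus below
$\rho$. Substitute $\rho X$ for $X$ and divide by $\epsilon\rho^{2r}$. The
result is monic, has its roots in the unit disc, and has $\ell_1$ norm at
most $2^{2r}$. As $\rho^{2r}=2^{O(b)}$, we can make the error in
\eqref{eq:pan} at most $\rho^{-2r}$ with $\beta=O(b\log b)$. The numbers
$\zeta_i=\rho\xi_i$ then give
$\|\tilde P-P-\epsilon X^{2r}\|_1\le\epsilon$, as required.

By this and Lemmas \ref{lem:tools} and \ref{lem:solve}, every check costs
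$r\pl(b)$, however crowded it is. The inverse $\sigma^{-1}$ takes $O(\log b)$
Newton steps. There are at most $2rK=32m$ candidates in total. This proves
the claims about cost and output size.

Now fix $f$, and let $h$ be the cell of $\theta_f$. Only check $h$ can assign
$\hat d_f$. By Lemmas \ref{lem:bank} and \ref{lem:load}, except with
probability $20s/m$, Lemma \ref{lem:local} applies with $z=z_f$ and
$c=\gamma_fd_f$. Except with further probability $2^{-b}$, the bound in part
(i) of that lemma holds. Assume both events.

If Step 4 assigns $\hat d_f$, then $|P(z)|\le2^{1-16b}$, and part (iii) gives
$|\Omega(z)-cP'(z)|\le2^{-12b}$. Since $|\gamma_fP'(z)|\ge2^{-4b}$, we obtain
$|\hat d_f-d_f|\le2^{-7b}$, including the evaluation errors.

It remains to show that $\hat d_f$ is assigned whenever $|d_f|>2^{-b}$. In
that case $|c|\ge2^{-2b}$, and part (ii) gives $|P(z)|\le2^{1-17b}$. Thus
$|\tilde P(z)|\le2^{2-17b}$ and
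$|\tilde P'(z)|\ge3\cdot2^{-3b}-4r\epsilon\ge2^{1-3b}$. The identity
$\tilde P'/\tilde P=\sum_i1/(X-\zeta_i)$ now shows that
\[
\min_i|z-\zeta_i|\le2r\,\frac{|\tilde P(z)|}{|\tilde P'(z)|}\le2^{-13b}.
\]
Since $B\|\theta_f-h/K\|\le1/32$ and $n\le2^b$, Step 3 rounds this root to
$\theta_f$. So $f$ is a candidate, and it passes both tests in Step 4.
\end{IEEEproof}

\begin{rem}
The choice $r=b$ balances two costs. Leakage of $2^{-\Theta(b)}$ calls for a
filter of length $\Theta(bm/r)$, which is $O(m)$ only if $r=\Omega(b)$.
Separating a tone from $r$ others loses $O(r)$ bits, which fit in a constant
number of words if $r=O(b)$.
\end{rem}

\section{Verification and Peeling}\label{sec:peel}

Let $J$ be the least integer with $10(3/2)^J\ge11+\log k$. Let $m_0$ be the
power of two in $[2^{24}k,2^{25}k)$, and put $m_i=2^{-i}m_0$. Since
$2^J\le(3/2)^{2J}\le(1.65+0.15\log k)^2\le4k$, we have $m_i\ge4$ for
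$i\le J$. The precision in round $i$ is
\[
b_i=b_*\quad\text{(integer case)},\qquad
b_i=64^{J-1-i}\,b_*\quad\text{(complex case)}.
\]
In the complex case, $b_0=O(b_*\log^{11}(2k))$. In both cases, $J$ and
$\log b_0$ are $O(\log b_*)$.

The decoder starts from $\hat a=0$. For $i=0,\dots,J-1$, it applies the
following rules with $m=m_i$ and $b=b_i$.
\begin{enumerate}
\item {[Checks]} Draw three independent odd residues $\sigma$. For each one,
read $\tilde x_{\sigma t}$ for $0\le t<256m$, and subtract
$\sum_f\hat a_fe(\sigma ft/n)$ using Lemma \ref{lem:tools}(iii). Compute
these differences within $2^{-62b}$. Run three independent scans on them to
obtain $\hat d^{(1)},\hat d^{(2)},\hat d^{(3)}$.
\item {[Verification]} Verify $f$ if $\hat d^{(1)}_f\ne0$ and
$|\hat d^{(1)}_f-\hat d^{(j)}_f|\le2^{1-b}$ for $j=2,3$.
\item {[Peeling]} For each verified $f$, add $\hat d^{(1)}_f$ to $\hat a_f$.
In the integer case, first round it to a nearest element of
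$\mathbb{Z}[\mathrm{i}]$. Skip any update that would make $|\hat a_f|>2L$.
\end{enumerate}

\begin{thm}\label{thm:main}
Suppose that $\|\tilde x-x\|_\infty\le2^{-62b_0}$ and that words have
$\Theta(b_0)$ bits. The decoder reads $O(k)$ entries of $\tilde x$, at
positions independent of $\tilde x$. It performs dense DFTs of total length
$O(k)$ and $k\pl(b_*)$ other operations, for a total time of
$O(k\log k)+k\pl(b_*)$. With probability at least $9/10$, its output
satisfies $\hat a=a$ in the integer case and $\|a-\hat a\|_1\le1/(4L)$ in the
complex case.
\end{thm}

For the analysis, we split the residual as $a-\hat a=d+w$, where $d$ is
sparse and $w$ is negligible. Initially, $d=a$ and $w=0$. Suppose that round
$i$ adds the vector $\Delta$ to $\hat a$. The entries of $d-\Delta$ of
modulus greater than $3\cdot2^{-b_i}$ form the new $d$, and the remaining
entries are added to $w$. Let $s_i$ be the number of non-zero entries of $d$
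at the start of round $i$.

In the integer case, $w$ is always zero. In the complex case, at the start of
round $i$,
\[
\|w\|_1\le3n\sum_{j<i}2^{-b_j}\le4n2^{-64b_i}\le2^{-63b_i}.
\]
In both cases, $\|d\|_1\le4nL\le2^{b_i}$, and the input to each scan
satisfies \eqref{eq:input} for this $d$. Theorem \ref{thm:scan} therefore
applies in every round, whatever has happened before.

\begin{lem}\label{lem:rec}
Condition on the rounds before round $i$. If $s_i\ge1$, then
$\mathbb{E}[s_{i+1}]\le2^{14}s_i^2/m_i$. If $s_i=0$, then
$\Pr[s_{i+1}>0]\le2^{-b_*}$.
\end{lem}
\begin{IEEEproof}
Write $s,m,b$ for $s_i,m_i,b_i$. Say that scan $j$ \emph{errs} at $f$ if
$|\hat d_f^{(j)}-d_f|>2^{-b}$. This has probability at most
$p=20s/m+2^{-b}$, and the three scans are independent.

Suppose that $d_f\ne0$ and no scan errs at $f$. If $\hat d_f^{(1)}=0$, then
$|d_f|\le2^{-b}$ and $\Delta_f=0$. Otherwise, $f$ is verified. The update is
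then made, because it puts $\hat a_f$ within $1\le L$ of $a_f$. In either
case $|d_f-\Delta_f|\le2^{-b}$, so $f$ leaves the support of $d$. The
expected number of old frequencies that remain is thus at most $3sp$.

Now suppose that $d_f=0$ and $f$ enters the support. Then $f$ was verified
with $|\hat d_f^{(1)}|>3\cdot2^{-b}$, so scans 2 and 3 both err at $f$. Given
scan 1, there are at most $32m$ frequencies with $\hat d_f^{(1)}\ne0$. Each
of them enters with probability at most $p^2$. Hence
\[
\mathbb{E}[s_{i+1}]\le3sp+32mp^2.
\]
For $s\ge1$, we have $p\le21s/m$, and $63+32\cdot21^2<2^{14}$. For $s=0$, the
right side is $32m2^{-2b}\le2^{-b_*}$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
We rescale the recursion. Let $\alpha_i=2^{14}s_i/m_i$ and
$\bar\alpha_i=2^{-10(3/2)^i}$, so that $\alpha_0\le\bar\alpha_0$. Condition
on a history with $\alpha_i\le\bar\alpha_i$. If $s_i\ge1$, Lemma
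\ref{lem:rec} gives $\mathbb{E}[\alpha_{i+1}]\le2\bar\alpha_i^2$. Since
$\bar\alpha_{i+1}=\bar\alpha_i^{3/2}$, Markov's inequality gives
\[
\Pr[\alpha_{i+1}>\bar\alpha_{i+1}]\le2\bar\alpha_i^{1/2}.
\]
If $s_i=0$, this probability is at most $2^{-b_*}$. So
$\alpha_J\le\bar\alpha_J$ except with probability
\[
2\sum_{i\ge0}2^{-5(3/2)^i}+J2^{-b_*}<0.1.
\]
On that event, $s_J\le2^{-14}m_0\bar\alpha_J<1$ by the choice of $J$. Hence
$d=0$ and $a-\hat a=w$. This vector vanishes in the integer case. In the
complex case, its $\ell_1$ norm is at most $4n2^{-b_*}\le1/(4L)$.

The number of samples is $768\sum_im_i=O(k)$, and their positions depend only
on the residues $\sigma$. The vector $\hat a$ never has more than
$32\sum_im_i=O(k)$ non-zero entries. By Lemma \ref{lem:tools}(iii) and
Theorem \ref{thm:scan}, round $i$ uses dense DFTs of total length $O(m_i)$
and $k\pl(b_*)$ other operations. These include sorting the lists for
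verification and peeling. Summing over the $J=O(\log b_*)$ rounds completes
the proof.
\end{IEEEproof}

\begin{rem}
The proof of Lemma \ref{lem:rec} shows why three checks are used. With two,
the bound on false verifications would be $32mp$. That is of order $s$ and
gives no contraction.
\end{rem}

\begin{rem}
The form of $n$ was used only in \eqref{eq:pair} and in drawing and inverting
$\sigma$. For other lengths, take $\sigma$ to be a uniform unit modulo $n$.
Rejection sampling and Euclid's algorithm add $(\log n)\pl(b_*)$ expected
operations. If $n$ is a prime power, then $q/\varphi(q)\le2$ and nothing else
changes. For arbitrary $n$, put $\kappa=n/\varphi(n)=O(\log\log n)$. The
bound in Lemma \ref{lem:rec} then grows by a factor of at most $\kappa^2$.
After doubling $b_*$, Theorem \ref{thm:main} holds with $\kappa^2k$ in place
of $k$ in the parameters and costs.
\end{rem}

\section{Information Theory and Sparse Transforms}\label{sec:it}

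For spectra that are only approximately sparse,
$\Omega(k\log(n/k)/\log\log n)$ samples are necessary \cite{HIKP}. Theorem
\ref{thm:main} is consistent with this for the reason given in \cite{ZP}. A
substantial noise floor limits the information in each measurement, whereas
our samples have $\Theta(\log n)$ reliable bits.

The same count shows that $O(k)$ samples is optimal. Let $L=n$, and consider
the $n^k$ spectra supported on $\{0,\dots,k-1\}$ with coefficients in
$\{1,\dots,n\}$. Present each signal rounded to the $O(\log n)$ bits required
by Theorem \ref{thm:main}. Once its random choices are fixed, an algorithm
that reads $p$ samples, even adaptively, has at most $2^{O(p\log n)}$
possible outputs. Success probability $9/10$ therefore forces $p=\Omega(k)$.

As for time, suppose that $k$ divides $n$ and that $a$ is supported on the
multiples of $n/k$. Then $x$ has period $k$, and finding $a$ is a dense
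transform of length $k$ under the same promise on the coefficients. Theorem
\ref{thm:main} gives a reduction in the other direction, to dense DFTs, with
additive overhead $k\pl(b_*)$. We do not claim that $k\log k$ is a lower
bound. Indeed, a slightly faster dense DFT in exact arithmetic has recently
been announced \cite{OAI}. Any faster dense algorithm that works at our
precision can be substituted directly.

\section{Conclusion}\label{sec:concl}

A verification decoder with subbands as checks computes the exactly sparse
Fourier transform from an optimal number of samples, for every support. Its
running time is that of dense transforms of total length $O(k)$, plus
$k(\log\log n)^{O(1)}$. The result is asymptotic: the constants are large and
have not been optimized, and only inverse-polynomial noise is tolerated. It
remains open to remove the additive term for very small $k$, to make the
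failure probability vanish without extra samples, and to treat higher
dimensions.

\appendices

\section{Proof of Lemma \ref{lem:tools}}\label{app:tools}
\begin{IEEEproof}
We use the classical algorithms of \cite{GG}. Products are computed by FFT.
Multipoint evaluation uses the product tree of the factors $X-z_\nu$ and its
remainder tree, with divisions done by Newton inversion of power series. For
(ii), split the terms into groups of at most $q$. In each group, add the
fractions $c_\nu/(1-z_\nu X)$ along a balanced tree, and expand the result
modulo $X^q$.

Each computation has $O(\log^2b)$ layers of polynomial sums, products,
truncations and reversals. Every exact intermediate polynomial has $\ell_1$
norm $2^{O(b)}$. Indeed, a product of at most $q$ of the linear factors has
norm at most $2^q$. The first $j=O(q)$ coefficients of $1/\prod(1-z_\nu X)$
have total modulus at most $\binom{q+j}{q}=2^{O(q)}$. Each remainder is the
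remainder of the original polynomial modulo one subproduct. Thus every
numerator, quotient and remainder is bounded by a sum of $O(q)$ products of a
constant number of these quantities and the input norms.

As long as the errors stay below one, a layer therefore enlarges them by a
factor of at most $2^{O(b)}$. It suffices to work with $O(b\log^2b)$ bits,
and an operation at that precision costs $\pl(b)$. This proves (i) and (ii).

For (iii), the case $M\le b$ follows from (ii). Otherwise, put $K_0=M/b$ and
write $\theta_\nu=(h_\nu+\xi_\nu)/K_0$, with $h_\nu$ an integer and
$0\le\xi_\nu<1$. Then
\[
\sum_\nu c_\nu e(\theta_\nu t)
=\sum_{j\ge0}\frac{(2\pi\mathrm{i}b)^j}{j!}\Bigl(\frac tM\Bigr)^j
\sum_{h=0}^{K_0-1}e(ht/K_0)\,\mu_{h,j},\qquad
\mu_{h,j}=\sum_{\nu:\,h_\nu=h}c_\nu\xi_\nu^j.
\]
Truncating to $j<q$, where $q$ is a large enough constant multiple of $b$,
gives the required accuracy. Compute all $\mu_{h,j}$ by (ii), in time
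$(p+K_0q)\pl(b)$. The sums over $h$ are $q$ DFTs of length $K_0$. For each
residue of $t$ modulo $K_0$, what remains is to evaluate one polynomial of
degree less than $q$ at $b$ points $t/M\in[0,1)$, and (i) applies. Finally,
$\sum_j(2\pi b)^j/j!=2^{O(b)}$, so it is enough to keep $O(b)$ bits between
these stages.
\end{IEEEproof}

\section{Proof of Lemma \ref{lem:solve}}\label{app:solve}

We pass to a Cauchy-like matrix and invert it by divide and conquer. The
recursion is the compression-free form \cite{Cardinal,JM} of the
Morf--Bitmead--Anderson algorithm. We give the details because we need a
bound on the precision. Apart from $r,b,\epsilon,H,T,v$ and $y$, notation is
local to this appendix.

\begin{IEEEproof}
\emph{Reduction.} The eigenvalues of $A=\epsilon^2I+H^*H$ lie in
$[2^{-40b},2^{3b}]$. Let $Z$ be the matrix of multiplication by $X$ modulo
$X^r-\frac12$. For $i,j\ge1$,
\[
(A-ZAZ^*)_{ij}=A_{ij}-A_{i-1,j-1}
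=\bar y_{r-1+i}\,y_{r-1+j}-\bar y_{i-1}\,y_{j-1}.
\]
Row $0$ and column $0$ of $A-ZAZ^*$ are determined by the first and last
columns of $A$, which are found by polynomial products. We thus obtain
$A-ZAZ^*=E_1E_2^*$, where $E_1$ and $E_2$ have four columns and entries of
size $2^{O(b)}$.

Let $\tau_i=2^{-1/r}e(i/r)$, $D=\operatorname{diag}(\tau_i)$ and
$W=(\tau_i^j)_{0\le i,j<r}$. Then $WZ=DW$. The matrix $W$ is a DFT matrix
times a diagonal matrix, and its singular values lie in
$[\sqrt r/2,\sqrt r]$. So $C=WAW^*$ is positive definite, with
$\|C\|,\|C^{-1}\|\le2^{O(b)}$, and $C-DCD^*=(WE_1)(WE_2)^*$. Equivalently,
\begin{equation}\label{eq:cauchy}
C_{ij}=\frac{(GF^\tr)_{ij}}{\alpha_i-\beta_j},\qquad
G=D^{-1}WE_1,\quad F=\overline{WE_2},\quad
\alpha_i=\tau_i^{-1},\quad\beta_j=\bar\tau_j.
\end{equation}
Here $|\alpha_i-\beta_j|\ge1/r$, and the matrix $(1/(\alpha_i-\beta_j))$ is a
Toeplitz matrix times a diagonal matrix. A contiguous block of any matrix of
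the form \eqref{eq:cauchy}, or its transpose, can therefore be applied to a
vector with a constant number of polynomial products.

\emph{Recursion.} Call a pair $(G,F)$ of four-column matrices, indexed by an
interval, an \emph{instance}. It defines a matrix $C$ by the first formula in
\eqref{eq:cauchy}. Its \emph{solution} is $(U,V)=(C^{-1}G,C^{-\tr}F)$.
Multiply the identity
$\operatorname{diag}(\alpha)C-C\operatorname{diag}(\beta)=GF^\tr$ by $C^{-1}$
on both sides. This gives
\begin{equation}\label{eq:inv}
(C^{-1})_{ij}=\frac{(UV^\tr)_{ij}}{\alpha_j-\beta_i},
\end{equation}
so the solution lets us apply $C^{-1}$ and its transpose quickly.

Split the interval into halves, and let $(U_1,V_1)$ solve the first half
$(G_1,F_1)$. Applying the same identity to the four blocks shows that the
Schur complement $C_{22}-C_{21}C_{11}^{-1}C_{12}$ is the matrix of the
instance
\begin{equation}\label{eq:schur}
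(G_2-C_{21}U_1,\ F_2-C_{12}^\tr V_1).
\end{equation}
If $(U_2,V_2)$ solves this second instance, block elimination gives
\begin{equation}\label{eq:merge}
U=\begin{pmatrix}U_1-C_{11}^{-1}C_{12}U_2\\U_2\end{pmatrix},\qquad
V=\begin{pmatrix}V_1-C_{11}^{-\tr}C_{21}^\tr V_2\\V_2\end{pmatrix}.
\end{equation}
Here $C_{11}^{-1}$ is applied through \eqref{eq:inv}. Instances of size one
are solved by division. The recursion uses $O(r\log^2r)$ arithmetic
operations.

\emph{Precision.} Consider first the run in exact arithmetic. Let $S$ be an
interval of the recursion, and let $R$ be the set of all indices before it.
Elimination in stages agrees with elimination in one step. So the matrix at
$S$ is $C_{SS}-C_{SR}C_{RR}^{-1}C_{RS}$, and the instance is
\[
(G_S-C_{SR}C_{RR}^{-1}G_R,\ F_S-C_{RS}^\tr C_{RR}^{-\tr}F_R),
\]
where $C,G,F$ are now the original data. Principal submatrices and Schur
complements of a positive definite matrix have eigenvalues between its
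extreme eigenvalues. Hence every matrix, inverse, instance and solution in
the exact run has norm $2^{O(b)}$, uniformly over $S$.

It follows that there is $\Gamma=2^{O(b)}$, with $\Gamma\ge4$, such that
three maps are $\Gamma$-Lipschitz in the maximum norm within distance
$1/\Gamma$ of their arguments in the exact run. They are the map from an
instance to its solution and the polynomial maps \eqref{eq:schur} and
\eqref{eq:merge}. Evaluate the last two maps and the base cases with error at
most $\delta=\Gamma^{-8(1+\log r)}$. This takes $O(b\log r)$ bits.

We claim the following. If a call of size $2^h$ receives an instance within
$\eta=\Gamma^{-4(h+1)}$ of the one in the exact run, then its output is
within $\Gamma^{4h}\delta$ of the true solution of the instance received.

The claim holds for $h=0$. For $h\ge1$, put
$\omega=\Gamma^{4(h-1)}\delta\le\eta$. By induction, the first recursive call
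has error at most $\omega$. The true second instance of the received input is
within $\Gamma^2\eta$ of its counterpart in the exact run. The computed
second instance is within $\Gamma\omega+\delta\le2\Gamma\omega$ of the true
one. The sum of these distances is at most $\Gamma^4\eta$, so induction
applies to the second call. Its output is within
$\omega+2\Gamma^2\omega\le3\Gamma^2\omega$ of the solution of the true second
instance. After \eqref{eq:merge}, the error is at most
$3\Gamma^3\omega+\delta\le\Gamma^4\omega$. All arguments used here are within
$4\Gamma^3\eta\le1/\Gamma$ of those in the exact run. This proves the claim.

Compute the original $(G,F)$ within $\delta$. The recursion then returns
$(U,V)$ within $1/\Gamma$, and we may take $\Gamma$ to be any sufficiently
large constant power of $2^b$. Finally, $Tv=\epsilon^2W^*C^{-1}Wv$ is
evaluated through \eqref{eq:inv} to the accuracy \eqref{eq:P}. Every number
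occupies $O(\log b)$ words, so the total time is $r\pl(b)$.
\end{IEEEproof}

\end{document}
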